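\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\newcommand{\Id}{\mathrm{Id}}

\title{The sharp exponential rate for ordinary lines\\ in high dimensional complex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The design matrix method shows that, in a well distributed finite subset of $\CC^d$, the proportion of pairs whose line contains a third point is at most $4/(d+1)$. The standard examples that nearly attain this bound are concentrated on a few lines. We show that if every hyperplane contains only a small fraction of the points, then the proportion is at most $d^{O(1)}(\sqrt3/2)^d$. The lattice points in a ball attain this up to the factor $d^{O(1)}$. The same argument gives a structure theorem for arbitrary sets of $n$ points. Apart from $\delta n^2$ exceptions, all pairs on non-ordinary lines are covered by a bounded number of flats of dimension $(2/\log(4/3)+o(1))\log(1/\delta)$, and this constant is best possible. We also show that sets which are not concentrated on hyperplanes determine elementary flats of bounded codimension.
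\end{abstract}

\section{Introduction}

Consider a set $\V$ of $n$ points in $\CC^d$. A line is {\em ordinary} if it contains exactly two points of $\V$, and {\em special} if it contains three or more. We write $t_2(\V)$ for the number of ordinary lines. A {\em special pair} is an ordered pair of distinct points of $\V$ on a special line, so the number of special pairs is
\[ s(\V)=n(n-1)-2t_2(\V). \]
Logarithms are natural, and throughout the paper
\[ \rho=\sqrt3/2 . \]

By the Sylvester--Gallai theorem, every finite non-collinear set in the real plane has an ordinary line. Green and Tao~\cite{gt13} showed that there are at least $n/2$ of them when $n$ is large. In the complex plane there may be none, but one more dimension is enough to force one.

\begin{theorem}[Kelly~\cite{kelly}]
A finite set that affinely spans $\CC^3$ determines an ordinary line.
\end{theorem}

Quantitative forms of Kelly's theorem come from the design matrix method of Barak, Dvir, Wigderson and Yehudayoff~\cite{bdwy}. Dvir, Saraf and Wigderson~\cite{dsw} proved with it that a set in which every point forms a special pair with $\delta n$ others has dimension $O(1/\delta)$. Basit, Dvir, Saraf and Wolf~\cite{bdsw} adapted the method to count ordinary lines. For non-degenerate sets they found $3n/2$ ordinary lines in $\CC^3$ and quadratically many in $\CC^4$. Kroeker and Lund~\cite{kl} recently obtained a quadratic bound in $\CC^3$, which de Zeeuw~\cite{dz} had proved over the reals. In higher dimensions the method gives the following inequality. It appears in \cite{bdsw} under a condition on the dependency matrix, and in this form it follows from work of de Borbon and Panov~\cite{dbp}; see \cite[Corollary 1.1]{kl}.

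\begin{theorem}\label{th:known}
Let $\V$ be a set of $n$ points in $\CC^d$, $d\ge3$, such that for each $j<d$ every $j$-dimensional flat contains at most $\frac{j+1}{d+1}n$ of them. Then
\[ t_2(\V)\ \ge\ \Big(1-\frac4{d+1}\Big)\frac{n^2}2+\frac32n. \]
\end{theorem}

Under this hypothesis there is very little room for improvement.

\begin{example}[Dowling configuration]\label{eg:dowling}
Take the points $[e_i-\zeta e_j]$ of $d$-dimensional projective space, where $0\le i<j\le d$ and $\zeta$ runs over the $m$-th roots of unity, $m\ge3$. Two of them form a special pair exactly when their index sets meet. As $m$ grows, the proportion of special pairs tends to $\frac4{d+1}-\frac2{d(d+1)}$.
\end{example}

The points of Example~\ref{eg:dowling} lie on $\binom{d+1}2$ lines, and all of its special lines lie in $\binom{d+1}3$ planes. So the example does not tell us how many collinearities are possible in a set that has no large part of lower dimension. We know of no earlier bound of smaller order than $1/d$ for such sets. The estimates of Dvir and Gopi~\cite{dg} and Zahl~\cite{zahl} for rich lines apply to them, but are informative only for lines containing many points.

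Our main result is that the proportion of special pairs in such a set is exponentially small, and it identifies the exact rate.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $\V$ be a set of $n$ points in $\CC^d$, $d\ge2$, with at most $\exp(-d^C)\,n$ points in any hyperplane. Then
\[ t_2(\V)\ \ge\ \Big(1-d^C\Big(\frac{\sqrt3}2\Big)^d\Big)\binom n2 . \]
\end{theorem}

The base $\sqrt3/2$ cannot be lowered, even for rational points.

\begin{proposition}\label{pr:lattice}
There is an absolute constant $c>0$ such that, for each $d\ge2$, there are sets $\V\subset\mathbb Q^d$ of size $n\to\infty$ with $o(n)$ points in any hyperplane and $s(\V)\ge c\,d^{-1/2}\rho^d n^2$.
\end{proposition}

If we assume nothing about the set, the same proof shows where its special lines are. Most of them lie in a few flats of logarithmic dimension.

\begin{theorem}\label{th:cover}
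There is an absolute constant $C$ with the following property. Let $\V$ be a set of $n$ points in a complex affine space of any dimension, and let $0<\delta\le1/10$. Then there are at most $\exp(\log^C(1/\delta))$ flats, each of dimension at most
\[ \frac{2}{\log(4/3)}\,\log\frac1\delta+C\log\log\frac1\delta, \]
such that all but at most $\delta n^2$ special pairs are contained in one of these flats.
\end{theorem}

For the sets in Proposition~\ref{pr:lattice}, a bounded number of proper flats cover only $o(n^2)$ pairs. The dimension in Theorem~\ref{th:cover} is therefore optimal up to $O(\log\log(1/\delta))$, even if the number of flats may be an arbitrary function of $\delta$.

Theorem~\ref{th:cover} is a projective relative of the Freiman--Bilu theorem (see \cite{gt06}) and of the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{ggmt}. The latter says that a subset of $\ZZ^D$ with doubling $K$ has a $K^{-O(1)}$ fraction of its points in a flat of dimension $O(\log K)$. Our bound on the number of flats is only quasi-polynomial. On the other hand, there is no group in our setting, since each collinear triple satisfies a linear relation with coefficients of its own.

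Finally, we turn to flats of higher dimension. A $k$-dimensional flat spanned by $\V$ is {\em elementary} if it contains exactly $k+1$ points of $\V$. Such flats are studied in \cite{bdwy,dsw,gk}. Geelen and Kroeker~\cite{gk} observed, using direct sums of Hesse configurations, that a set spanning $\CC^d$ need not have an elementary flat of dimension $(d+1)/3$. Under the hypothesis of Theorem~\ref{th:main}, most tuples span elementary flats until the codimension falls to an absolute constant.

\begin{theorem}\label{th:flats}
There is an absolute constant $C$ with the following property. Let $\V$ be a set of $n$ points in $\CC^d$ with at most $\exp(-d^C)\,n$ points in any hyperplane, and let $1\le k\le d-2$. Then $k+1$ independent uniformly random points of $\V$ span an elementary $k$-dimensional flat with probability at least
\[ 1-(d-k)^C\rho^{\,d-k}. \]
\end{theorem}

We have not tried to optimize $C$, and the results are of interest only in large dimension. In particular they do not narrow the gap between $n^2/40$ and $n^2/12$ that \cite{kl} leaves in $\CC^3$.

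\paragraph{Organization:} Section~\ref{sec:overview} outlines the argument and credits the ideas that it borrows. Section~\ref{sec:prelims} collects known tools. In Section~\ref{sec:extremal} we construct a distribution on collinear triples and bound its mutual information from above. Section~\ref{sec:gauss} proves the matching lower bound. The results stated above are deduced in Section~\ref{sec:proofs}.

\section{Proof overview}\label{sec:overview}

Represent the points by unit vectors in $\CC^{d+1}$. After a change of basis, the mean of $|\langle u,v\rangle|^2$ over all pairs is about $1/(d+1)$, whereas its mean over the pairs in a collinear triple is at least $1/4$. This comparison is the source of the bound $4/(d+1)$; see \cite{dswlcc,dbp,kl}. To do better one needs to know much more than the second moments of the vectors, and we have no control over their distribution. We therefore replace the uniform distribution by another one.

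Choose a family of collinear triples in which two points determine the third, with one triple for each special pair. Suppose that it has $\delta n^2$ members. We weight the points so as to maximize the sum of $f_1(x)f_2(y)f_3(z)$ over the family, subject to $\|f_i\|_p=1$ for an exponent $p$ slightly larger than $3/2$. The maximizer defines a random triple $(X_1,X_2,X_3)$ with three properties (Lemma~\ref{le:extremal}). Its support is large. The mutual information $I(X_i;X_j)$ is on average at most about $\log(1/\delta)$. And it satisfies a form of H\"older's inequality with the exponent $p$ in place of $3$. It is then enough to show that if the support spans $r$ dimensions, the mutual information is at least $r\log(1/\rho)-O(1)$.

The first step is to deal with the coefficients. The H\"older inequality forces many of the triples to have dependency coefficients of comparable size. By the pigeonhole principle we can pass to a subfamily on which the coefficients are nearly constant, and maximize again (Lemma~\ref{le:additive}). This loses only a factor polynomial in $r$. We obtain three random vectors whose sum is nearly zero.

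The second step shows that, in a suitable projection and up to a small amount of noise, these vectors are Gaussian. We observe the triple through Gaussian noise of decreasing strength. Linear algebra shows that the three points together gain information at least $3/2$ times as fast as the triple does. The H\"older inequality bounds the same ratio by $p$. Near equality forces the conditional covariance of the triple to have a rotational symmetry. A symmetric tensor of order three cannot have the corresponding symmetry, so the conditional third moments nearly vanish. The covariance then evolves as it would for a Gaussian. Three standard real Gaussians with sum zero have pairwise correlation $-1/2$, so any two of them share $\frac12\log\frac43=\log(1/\rho)$ of information. This is where $\rho$ comes from.

Several ingredients have precedents. The number $\rho$ is the sharp constant in Young's inequality with exponents $3/2$, due to Beckner~\cite{beckner} and Brascamp and Lieb~\cite{bl}, and the maximizers of that inequality are Gaussian (see also \cite{lieb}). Passing to a distribution that is extremal for a penalized entropy functional is the strategy of \cite{ggmt}. The duality between H\"older-type and entropy inequalities is from Carlen and Cordero-Erausquin~\cite{cce}. The observation process is Eldan's stochastic localization~\cite{eldan}. Eldan and Mikulincer~\cite{em} used a related process to study near equality in the Shannon--Stam inequality.

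\section{Preliminaries}\label{sec:prelims}

We write $|\cdot|$ for the Euclidean norm of a vector, and also for the Hilbert--Schmidt norm of a matrix or tensor. Entropy, differential entropy and mutual information are denoted by $H$, $h$ and $I$. Implicit constants are absolute unless a subscript says otherwise.

\subsection{Latin squares and dependency systems}

\begin{definition}[Dependency system]
Let $v_1,\dots,v_n$ be nonzero vectors in a complex vector space. A set $\T\subseteq[n]^3$ is a {\em dependency system} if
\begin{enumerate}
\item two distinct triples of $\T$ agree in at most one coordinate;
\item for each $(x,y,z)\in\T$, the vectors $v_x,v_y,v_z$ satisfy a linear relation with three nonzero coefficients.
\end{enumerate}
A triple {\em lies in} a subspace if its three vectors do.
\end{definition}

A dependency system has at most $n^2$ triples, and each of its subsets is again a dependency system. A subspace containing $\gamma n^2$ of the triples contains $v_x$ for at least $\sqrt\gamma\,n$ indices $x$. The following construction is from \cite{bdwy}.

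\begin{lemma}\label{le:latin}
Let $\V$ be a finite set in a complex projective space, with a representing vector chosen for each point. There is a dependency system on these vectors such that $(x,y,z)\mapsto(x,y)$ is a bijection from the system to the set of special pairs.
\end{lemma}

\begin{proof}
For every $q\ge3$ there is a $q\times q$ Latin square $L$ with $L_{xx}=x$ for all $x$~\cite{hilton}. On each special line, index such a square by the points of $\V$ on the line and take the triples $(x,y,L_{xy})$ with $x\ne y$. Each consists of three distinct collinear points. Any two coordinates determine the line, and then the third coordinate.
\end{proof}

A point $v\in\CC^d$ will be represented by the vector $(v,1)\in\CC^{d+1}$.

\subsection{Scaling}

We need a consequence of Barthe's theorem~\cite{barthe}.

\begin{lemma}\label{le:barthe}
Let $v$ be a random nonzero complex vector taking finitely many values. Suppose that $\Pr[v\in W]\le\beta\dim W$ for every subspace $W$. Then there is an invertible linear map $A$ of the span of these values such that $u=Av/|Av|$ satisfies $\EE\,uu^*\preceq6\beta\,\Id$.
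\end{lemma}

\begin{proof}
We use the following statement, which is \cite[Lemma 2.1]{kl}. Suppose that a finite multiset of nonzero vectors $v_j$ spans $\CC^D$ and has at most $\tau\dim W$ members in each subspace $W$. Then for every $\epsilon>0$ there is an invertible $A$ such that the vectors $u_j=Av_j/|Av_j|$ satisfy $\sum_ju_ju_j^*\preceq(\tau+\epsilon)\Id$.

Choose a multiset, of size $N$ say, whose relative frequencies are within a factor of two of the probabilities of the values of $v$. Apply the statement with $\tau=2\beta N$ and $\epsilon=\beta N$.
\end{proof}

\subsection{Gaussian channels}

Let $X$ be a random variable taking finitely many values, and let $T=T(X)$ take values in a real Euclidean space. Let $(B_t)$ be a standard Brownian motion in that space, independent of $X$. Put
\begin{equation}\label{eq:channel}
G_t=tT+B_t,\qquad T^\circ_t=T-\EE[T\mid G_t],\qquad
\Gamma_t=\EE[(T_t^\circ)^{\otimes2}\mid G_t],\qquad
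\Theta_t=\EE[(T_t^\circ)^{\otimes3}\mid G_t].
\end{equation}

\begin{lemma}\label{le:channel}
\begin{enumerate}
\item For every function $X'$ of $X$,
\[ I(X';G_t)=\frac12\int_0^t\EE\big|\EE[T_s^\circ\mid G_s,X']\big|^2\,ds. \]
In particular, $I(X;G_t)=I(T;G_t)=\frac12\int_0^t\EE|T_s^\circ|^2\,ds=\frac12\int_0^t\EE\tr\Gamma_s\,ds$.
\item There is a standard Brownian motion $(\widetilde B_t)$ in the filtration of $(G_t)$ such that
\[ d\Gamma_t=\Theta_t(\cdot,\cdot,d\widetilde B_t)-\Gamma_t^2\,dt. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $I(T;G_t)$ is the identity of Guo, Shamai and Verd\'u~\cite{gsv}. Applied conditionally on $X'$, it gives $I(T;G_t\mid X')=\frac12\int_0^t\EE|T-\EE[T\mid G_s,X']|^2ds$. Item 1 follows from $I(X';G_t)=I(T;G_t)-I(T;G_t\mid X')$ and Pythagoras' theorem.

Item 2 is the covariance equation of stochastic localization~\cite{eldan,am}. We recall its derivation. Given the path up to time $t$, the conditional probability $\pi_t(x)$ that $X=x$ is proportional to $\pi_0(x)\exp(\langle G_t,T(x)\rangle-t|T(x)|^2/2)$. Put $M_t=\EE[T\mid G_t]$. Then $\widetilde B_t=G_t-\int_0^tM_s\,ds$ is a Brownian motion, and $d\pi_t(x)=\pi_t(x)\langle T(x)-M_t,d\widetilde B_t\rangle$. Hence $dM_t=\Gamma_t\,d\widetilde B_t$. Now apply It\^o's formula to $\Gamma_t=\sum_x\pi_t(x)T(x)^{\otimes2}-M_t^{\otimes2}$.
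\end{proof}

Since $T$ is bounded, all the stochastic integrals below have mean zero.

\section{The extremal distribution}\label{sec:extremal}

In this section and the next, we fix
\[ 0<\eta\le\frac1{100},\qquad p=\frac32(1+\eta). \]

\begin{definition}[Extremal distribution]
For a nonempty dependency system $\cS\subseteq[n]^3$, let
\[ Z(\cS)=\max\sum_{(x,y,z)\in\cS}f_1(x)f_2(y)f_3(z),\qquad \Delta(\cS)=Z(\cS)\,n^{3/p-2}, \]
where the maximum is over $f_1,f_2,f_3:[n]\to[0,\infty)$ with $\sum_xf_i(x)^p=1$. For a maximizer, the probability distribution
\[ \mu(x,y,z)=f_1(x)f_2(y)f_3(z)/Z(\cS) \]
on $\cS$ is called {\em extremal}.
\end{definition}

Constant functions show that
\begin{equation}\label{eq:density}
\Delta(\cS)\ge|\cS|/n^2 .
\end{equation}
Using the maximizer for $\cS$ on a nonempty subset $\cS'\subseteq\cS$ shows that
\begin{equation}\label{eq:restrict}
\Delta(\cS')\ge\mu(\cS')\,\Delta(\cS).
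\end{equation}

\begin{lemma}\label{le:extremal}
Let $X=(X_1,X_2,X_3)$ have an extremal distribution $\mu$ on $\cS$, and write $\Delta=\Delta(\cS)$.
\begin{enumerate}
\item The support of $\mu$ contains at least $\Delta^{(1+\eta)/\eta}n^2$ triples.
\item $\frac13\sum_{i<j}I(X_i;X_j)\le(1+\eta)\log(1/\Delta)$.
\item For all nonnegative functions $F_1,F_2,F_3$,
\begin{equation}\label{eq:holder}
\EE\prod_{i=1}^3F_i(X_i)\ \le\ \prod_{i=1}^3\big(\EE F_i(X_i)^p\big)^{1/p}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=Z(\cS)$, and let $g(x)$ be the sum of $f_2(y)f_3(z)$ over the triples $(x,y,z)\in\cS$. The function $f_1$ maximizes $\sum_xf_1(x)g(x)$, so the equality case of H\"older's inequality gives $g=Zf_1^{p-1}$. Thus $X_1$ has distribution $f_1^p$, and likewise $X_i$ has distribution $\mu_i=f_i^p$. Applying the definition of $Z$ to the functions $f_iF_i$ now gives \eqref{eq:holder}.

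Take expectations in $\log\mu(X)=\frac1p\sum_i\log\mu_i(X_i)-\log Z$ to get $\sum_iH(X_i)=p(H(X)-\log Z)$. Any two coordinates determine $X$, so
\begin{align*}
\sum_{i<j}I(X_i;X_j)&=2\sum_iH(X_i)-3H(X)=3\eta H(X)-3(1+\eta)\log Z\\
&=3\eta\big(H(X)-2\log n\big)+3(1+\eta)\log(1/\Delta).
\end{align*}
Item 2 follows because $H(X)\le2\log n$. The left side is nonnegative, so $H(X)\ge2\log n+\frac{1+\eta}\eta\log\Delta$, which gives Item 1.
\end{proof}

We will use three consequences of \eqref{eq:holder}.

\begin{lemma}\label{le:consequences}
Let $X$ have an extremal distribution $\mu$.
\begin{enumerate}
\item If the random vectors $\phi_i=\phi_i(X_i)$ have mean zero, then $\EE|\sum_i\phi_i|^2\le p\sum_i\EE|\phi_i|^2$.
\item For every random vector $G$ defined jointly with $X$, we have $\sum_iI(X_i;G)\le p\,I(X;G)$.
\item If $i\ne j$, a random variable that is both a function of $X_i$ and a function of $X_j$ is constant.
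\end{enumerate}
\end{lemma}

\begin{proof}
In Item 1 we may assume that the $\phi_i$ are real scalars. Put $F_i=1+\epsilon\phi_i$ in \eqref{eq:holder} and compare the terms of order $\epsilon^2$. This gives $\sum_{i<j}\EE\phi_i\phi_j\le\frac{p-1}2\sum_i\EE\phi_i^2$, as required.

For Item 2, let $\nu$ be a distribution on the support of $\mu$ with marginals $\nu_i$, and put $F_i=(\nu_i/\mu_i)^{1/p}$. Jensen's inequality and \eqref{eq:holder} give the following bound on relative entropies:
\[ \frac1p\sum_iD(\nu_i\|\mu_i)-D(\nu\|\mu)=\EE_\nu\log\frac{\mu F_1F_2F_3}{\nu}\le\log\EE_\mu F_1F_2F_3\le0 . \]
Take $\nu$ to be the conditional distribution of $X$ given $G$, and average.

For Item 3, suppose that some value is taken with probability $q>0$. Indicator functions in \eqref{eq:holder} give $q\le q^{2/p}$. Since $p<2$, we get $q=1$.
\end{proof}

Next we make the coefficients of the dependencies nearly constant.

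\begin{definition}
A dependency system $\cS$ is {\em nearly additive} if there are nonzero multiples $w_i(x)$ of $v_x$, for $i\in\{1,2,3\}$ and $x\in[n]$, such that every $(x_1,x_2,x_3)\in\cS$ satisfies
\[ \sum_{i=1}^3(1+\epsilon_i)\,w_i(x_i)=0 \]
for some complex numbers $\epsilon_i$ with $|\epsilon_i|\le\eta$. The $\epsilon_i$ may depend on the triple.
\end{definition}

\begin{lemma}\label{le:additive}
There is an absolute constant $c>0$ such that every nonempty dependency system $\T$ has a subset $\cS$ with $\Delta(\cS)\ge c\eta^4\Delta(\T)$ for which at least one of the following holds:
\begin{enumerate}
\item The support of each extremal distribution on $\cS$ lies in a subspace of dimension at most $1000$;
\item $\cS$ is nearly additive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ have an extremal distribution $\mu$ on $\T$, and let $\beta=1/1000$. Let $v=v_{X_J}$, where $J\in\{1,2,3\}$ is uniform and independent of $X$.

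{\bf Case 1:} $\Pr[v\in W]>\beta\dim W$ for some subspace $W$. Then $1\le\dim W<1000$, and without loss of generality $\Pr[v_{X_1}\in W]>\beta$. Let $\cS$ consist of the triples whose first vector is in $W$. By \eqref{eq:restrict}, $\Delta(\cS)\ge\beta\Delta(\T)$. For $(x,y,z)\in\cS$ we have $W+\CC v_y=W+\CC v_z$. By Item 3 of Lemma~\ref{le:consequences}, this subspace is constant on the support of any extremal distribution on $\cS$. So the first alternative holds.

{\bf Case 2:} there is no such subspace. Take $A$ from Lemma~\ref{le:barthe}, and put
\[ u_i=Av_{X_i}/|Av_{X_i}|,\qquad P=\sum_{i=1}^3u_iu_i^* . \]
The positive semidefinite matrix $\EE P$ has trace $3$ and eigenvalues at most $18\beta$, so $|\EE P|^2\le54\beta$. Item 1 of Lemma~\ref{le:consequences}, applied to the matrices $u_iu_i^*-\EE u_iu_i^*$, gives
\[ \EE|P|^2\le3p+54\beta<4.6 . \]
The matrix $P$ has trace $3$ and rank at most $2$. Write its two largest eigenvalues as $\frac32\pm\lambda$ with $\lambda\ge0$, so that $|P|^2=4.5+2\lambda^2$. Then $\EE\lambda^2<1/20$, and $\lambda\le1/3$ with probability at least $1/2$.

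Consider a triple with $\lambda\le1/3$, and let $\alpha\in\CC^3$ be a unit vector with $\sum_i\alpha_iu_i=0$. The Gram matrix of $u_1,u_2,u_3$ has $\alpha$ in its kernel, and its other eigenvalues are $\frac32\pm\lambda$. It therefore differs from $\frac32(\Id-\alpha\alpha^*)$ by at most $1/3$ in operator norm. Its diagonal entries are $1$, so $\frac19\le|\alpha_i|^2\le\frac59$. In particular, $\alpha_2/\alpha_1$ and $\alpha_3/\alpha_1$ lie in the annulus $\frac13\le|z|\le3$.

This annulus contains an $(\eta/3)$-net of size $O(\eta^{-2})$. Hence there are points $b_2,b_3$ of the net and a subset $\cS$ of the support of $\mu$, with $\mu(\cS)=\Omega(\eta^4)$, on which $|\alpha_i/\alpha_1-b_i|\le\eta|b_i|$ for $i=2,3$. Set $b_1=1$ and $w_i(x)=b_iv_x/|Av_x|$ for the indices that occur in $\cS$. These vectors show that $\cS$ is nearly additive, and \eqref{eq:restrict} gives the bound on $\Delta(\cS)$.
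\end{proof}

\section{A lower bound on the mutual information}\label{sec:gauss}

This section proves the following proposition.

\begin{proposition}\label{pr:information}
There is an absolute constant $C_0$ with the following property. Let $r\ge4$ and $\eta\le r^{-C_0}$, and let $X$ have an extremal distribution on a nearly additive system. Suppose that the vectors occurring in its support span at least $r$ dimensions. Then for all $i\ne j$,
\[ I(X_i;X_j)\ \ge\ r\log(1/\rho)-2 . \]
\end{proposition}

\subsection{Two lemmas}

The first lemma lets us control higher moments by second moments.

\begin{lemma}\label{le:moments}
Let $X$ have an extremal distribution. Let $U_i=U_i(X_i)$ be complex random vectors such that $\sum_i(1+\epsilon_i)U_i=0$ for some random $\epsilon_i$ with $|\epsilon_i|\le\eta$. If $\sigma>0$ and $\EE|U_i|^2\le\sigma^2$ for all $i$, then $\EE|U_i|^{10}=O(\sigma^{10})$ for all $i$.
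\end{lemma}

\begin{proof}
Let $q(\lambda)=\max_i\Pr[|U_i|>\lambda]$. If $|U_i|>3\lambda$, then $|U_j|>\lambda$ for some $j\ne i$. So \eqref{eq:holder} gives $q(3\lambda)\le2q(\lambda)^{2/p}\le2q(\lambda)^{5/4}$, which we write as $16q(3\lambda)\le(16q(\lambda))^{5/4}$. By Chebyshev's inequality, $16q(8\sigma)\le1/4$. Hence $q(3^k\cdot8\sigma)\le4^{-(5/4)^k}$ for all $k\ge0$, and the lemma follows.
\end{proof}

Fix unit vectors $a_1,a_2,a_3\in\RR^2$ with sum zero, and let $a_i^\perp$ be a unit vector perpendicular to $a_i$. We identify real $m\times2$ matrices with elements of $\RR^m\otimes\RR^2$. Every such matrix $T$ satisfies
\begin{equation}\label{eq:frame}
|T|^2=|Ta_i|^2+|Ta_i^\perp|^2,\qquad \sum_{i=1}^3|Ta_i|^2=\frac32|T|^2 .
\end{equation}
Let $A$ be a symmetric tensor of order two or three on $\RR^m\otimes\RR^2$. We write $A^{[i]}$ for the tensor obtained by restricting the first argument to $\RR^m\otimes a_i$ and the second to $\RR^m\otimes a_i^\perp$. The third argument, if there is one, is not restricted.

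\begin{lemma}\label{le:tensor}
Let $A$ be as above, and let $\epsilon=|A^{[1]}|+|A^{[2]}|$.
\begin{enumerate}
\item If $A$ has order two, then $|A-\Sigma\otimes\Id_2|=O(\epsilon)$ for some $m\times m$ matrix $\Sigma$.
\item If $A$ has order three, then $|A|=O(\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a bilinear form $M$ on $\RR^2$ satisfies
\begin{equation}\label{eq:diagonal}
M(a_i,a_i^\perp)=M(a_i^\perp,a_i)=0\qquad(i=1,2).
\end{equation}
Then $M$ is symmetric and has the eigenvectors $a_1$ and $a_2$. These are neither parallel nor perpendicular, so $M$ is a multiple of the inner product. The space of forms has fixed dimension. It follows that the distance from an arbitrary $M$ to the multiples of the inner product is at most a constant times the norm of the four numbers in \eqref{eq:diagonal}. For the block $M(x,y)=A(e_j\otimes x,e_k\otimes y)$, these numbers are the $(j,k)$ and $(k,j)$ entries of $A^{[1]}$ and $A^{[2]}$. Squaring and summing over $j$ and $k$ gives Item 1.

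Now let $M$ be a trilinear form on $\RR^2$. Suppose that $M(\cdot,\cdot,z)$ and $M(\cdot,z,\cdot)$ satisfy \eqref{eq:diagonal} for both standard basis vectors $z$. Then $M(x,y,z)=\langle x,y\rangle\phi(z)=\langle x,z\rangle\psi(y)$ for some linear forms $\phi$ and $\psi$. Taking $x=y\perp z$ shows that $\phi=0$, so $M=0$. Hence the norm of an arbitrary trilinear $M$ is at most a constant times the norm of the sixteen numbers involved in these conditions. For the block $M(x,y,z)=A(e_j\otimes x,e_k\otimes y,e_l\otimes z)$, symmetry of $A$ shows that these numbers are entries of $A^{[1]}$ and $A^{[2]}$ indexed by permutations of $(j,k,l)$. Each entry is used $O(1)$ times, so squaring and summing gives Item 2.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:information}}

The hypotheses are preserved by permuting the three coordinates, so it suffices to bound $I(X_1;X_2)$. Call a quantity {\em negligible} if its norm is at most $r^K\eta^b$ for some absolute constants $K,b>0$ that do not depend on $C_0$. The symbol $\xi$ stands for a negligible number or matrix, which may change from line to line. At the end we take $C_0$ large enough to make each of these finitely many errors small.

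\paragraph{Step 1: Normalization.}
Apply a linear map onto $\CC^r$ to the vectors $w_i(X_i)$. By the hypothesis on their span, we can choose it so that the images $U_i$ satisfy $\frac13\sum_i\EE\,U_iU_i^*=\Id$. We still have $\sum_i(1+\epsilon_i)U_i=0$. Since $\EE|U_i|^2\le3r$, Lemma~\ref{le:moments} gives $\EE|U_i|^{10}=O(r^5)$.

Next we pass to centered real vectors. Regard $\CC^r$ as a real space of dimension $2r$, and consider the quadratic form
\[ Q(g)=\frac13\sum_i\EE\big(\re\langle U_i,g\rangle\big)^2 . \]
It satisfies $Q(g)+Q(\sqrt{-1}\,g)=|g|^2$. Let $E$ be the real span of its eigenvectors with eigenvalue less than $1/2$. Then $E\cap\sqrt{-1}\,E=\{0\}$, so $E$ has real dimension at most $r$. Put $m=r-3$. In the real orthogonal complement of $E$ we can choose $Q$-orthonormal vectors $g_1,\dots,g_m$ with $\re\langle\EE U_i,g_j\rangle=0$ for all $i$ and $j$. They satisfy $|g_j|^2\le2$. Define a real linear map $\Lambda:\CC^r\to\RR^m$ by $\Lambda u=(\re\langle u,g_j\rangle)_j$. Then
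\[ |\Lambda u|^2\le2m|u|^2,\qquad \EE\,\Lambda U_i=0,\qquad \frac13\sum_i\Cov(\Lambda U_i)=\Id_m . \]

Let $T$ be the random $m\times2$ matrix defined by $Ta_1=\Lambda U_1$ and $Ta_2=\Lambda U_2$. Then
\[ Ta_3=\Lambda U_3+R,\qquad\text{where } R=\Lambda\Big(\sum_i\epsilon_iU_i\Big). \]
The estimates above give
\begin{equation}\label{eq:setup}
\EE|T|^{10}\le r^{O(1)},\qquad \EE|R|^2=\xi,\qquad \frac13\sum_i\Cov(Ta_i)=\Id_m+\xi .
\end{equation}
From now on we use the notation \eqref{eq:channel} for this $T$. Since $|\Gamma_s|\le\tr\Gamma_s\le\EE[\,|T|^2\mid G_s]$, we have
\begin{equation}\label{eq:gammamoment}
\EE|\Gamma_s|^5\le r^{O(1)}\qquad\text{for all } s\ge0 .
\end{equation}

\paragraph{Step 2: The mixed covariances are small.}
Let $T_{s,i}=\EE[T_s^\circ\mid G_s,X_i]$. For $i=1,2$, the vector $Ta_i$ is a function of $X_i$, so $T_{s,i}a_i=T_s^\circ a_i$. For $i=3$, the vector $T_s^\circ a_3-R$ is a function of $(G_s,X_3)$. Conditional expectation is an orthogonal projection, so
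\[ \EE|T_s^\circ a_3|^2-\EE|T_{s,3}a_3|^2=\EE|T_s^\circ a_3-T_{s,3}a_3|^2\le\EE|R|^2 . \]
Put $\gamma(s)=\EE|T_{s,1}a_1^\perp|^2+\EE|T_{s,2}a_2^\perp|^2$. By \eqref{eq:frame},
\[ \sum_{i=1}^3\EE|T_{s,i}|^2\ \ge\ \frac32\,\EE|T_s^\circ|^2-\EE|R|^2+\gamma(s). \]
On the other hand, Item 2 of Lemma~\ref{le:consequences}, applied to $G_{2m}$, and Item 1 of Lemma~\ref{le:channel} give
\[ \int_0^{2m}\sum_{i=1}^3\EE|T_{s,i}|^2\,ds\ \le\ \frac32(1+\eta)\int_0^{2m}\EE|T_s^\circ|^2\,ds . \]
Since $\EE|T_s^\circ|^2\le\EE|T|^2$, comparing the two inequalities yields
\[ \int_0^{2m}\gamma(s)\,ds\le2m\Big(\frac32\eta\,\EE|T|^2+\EE|R|^2\Big)=\xi . \]
For $i=1,2$, conditioning first on $(G_s,X_i)$ shows that
\[ \Gamma_s^{[i]}=\EE\big[T_s^\circ a_i\otimes T_s^\circ a_i^\perp\mid G_s\big]=\EE\big[T_s^\circ a_i\otimes T_{s,i}a_i^\perp\mid G_s\big]. \]
Thus $\EE|\Gamma_s^{[i]}|\le(\EE|T|^2)^{1/2}\gamma(s)^{1/2}$, and by the Cauchy--Schwarz inequality,
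\begin{equation}\label{eq:mixed}
\int_0^{2m}\big(\EE|\Gamma_s^{[1]}|+\EE|\Gamma_s^{[2]}|\big)\,ds=\xi .
\end{equation}
Fix a time $t\in[m,2m]$ at which the integrand in \eqref{eq:mixed} is negligible.

\paragraph{Step 3: The third moments are small.}
Let $i\in\{1,2\}$. By Item 2 of Lemma~\ref{le:channel} and It\^o's formula,
\[ |\Gamma_0^{[i]}|^2+\int_0^t\EE|\Theta_s^{[i]}|^2\,ds\ =\ \EE|\Gamma_t^{[i]}|^2+2\int_0^t\EE\big\langle\Gamma_s^{[i]},(\Gamma_s^2)^{[i]}\big\rangle\,ds . \]
Since $|\Gamma_s^{[i]}|\le|\Gamma_s|$ and $|\Gamma_s^2|\le|\Gamma_s|^2$, the Cauchy--Schwarz inequality gives
\[ \EE|\Gamma_t^{[i]}|^2\le\big(\EE|\Gamma_t^{[i]}|\cdot\EE|\Gamma_t|^3\big)^{1/2},\qquad
\EE\big|\big\langle\Gamma_s^{[i]},(\Gamma_s^2)^{[i]}\big\rangle\big|\le\big(\EE|\Gamma_s^{[i]}|\cdot\EE|\Gamma_s|^5\big)^{1/2}. \]
By \eqref{eq:gammamoment}, \eqref{eq:mixed} and the choice of $t$, the right side of the identity is negligible. Both terms on its left side are nonnegative, so both are negligible.

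We now apply Lemma~\ref{le:tensor}. Item 1 shows that $\Gamma_0=\Sigma\otimes\Id_2+\xi$ for some $\Sigma$, and the last part of \eqref{eq:setup} then forces $\Sigma=\Id_m+\xi$. Item 2 applies to each $\Theta_s$. We conclude that
\begin{equation}\label{eq:third}
\Cov(T)=\Gamma_0=\Id_{2m}+\xi,\qquad \int_0^t\EE|\Theta_s|^2\,ds=\xi .
\end{equation}

\paragraph{Step 4: The covariance follows that of a Gaussian.}
Let $D_s=\Gamma_s-(1+s)^{-1}\Id$. Then
\[ dD_s=\Theta_s(\cdot,\cdot,d\widetilde B_s)-D_s\big(\Gamma_s+(1+s)^{-1}\Id\big)\,ds . \]
The matrices $D_s^2$ and $\Gamma_s+(1+s)^{-1}\Id$ are positive semidefinite, so the trace of their product is nonnegative. It\^o's formula and \eqref{eq:third} therefore give, for every $s\le t$,
\[ \EE|D_s|^2\le|D_0|^2+\int_0^t\EE|\Theta_u|^2\,du=\xi . \]
Hence $\EE\tr\Gamma_s=2m/(1+s)+\xi$ uniformly for $s\le t$. By Lemma~\ref{le:channel},
\begin{equation}\label{eq:capacity}
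I(T;G_t)=m\log(1+t)+\xi .
\end{equation}

\paragraph{Step 5: The mutual information.}
Let $\widehat T=G_t/t$, which is $T$ plus an independent Gaussian with covariance $t^{-1}\Id_{2m}$. Put $\sigma^2=1+1/t$. By \eqref{eq:third} and \eqref{eq:capacity},
\[ \Cov(\widehat T)=\sigma^2\Id_{2m}+\xi,\qquad h(\widehat T)=I(T;G_t)+m\log\frac{2\pi e}t=m\log(2\pi e\sigma^2)+\xi . \]
A Gaussian has the largest entropy among random vectors with a given covariance. Applying this to $\widehat Ta_i^\perp$ and using subadditivity of entropy, we get
\begin{equation}\label{eq:marginal}
h(\widehat Ta_i)\ \ge\ h(\widehat T)-h(\widehat Ta_i^\perp)\ \ge\ \frac m2\log(2\pi e\sigma^2)-\xi .
\end{equation}

For $i=1,2$ let $Y_i=Ta_i+N_i/\sqrt t$, where $N_1$ and $N_2$ are standard Gaussian vectors independent of each other and of $X$. Each $Y_i$ has the same distribution as $\widehat Ta_i$, so it satisfies the bound \eqref{eq:marginal}. Since $\langle a_1,a_2\rangle=-1/2$,
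\[ \Cov\begin{pmatrix}Y_1\\Y_2\end{pmatrix}=\begin{pmatrix}\sigma^2\Id_m&-\frac12\Id_m\\-\frac12\Id_m&\sigma^2\Id_m\end{pmatrix}+\xi . \]
The eigenvalues of the displayed block matrix are at least $1/2$. So for $C_0$ large the error changes the logarithm of the determinant negligibly, and
\[ h(Y_1,Y_2)\le\frac m2\log\Big((2\pi e)^2\Big(\sigma^4-\frac14\Big)\Big)+\xi . \]
Each $Y_i$ is a function of $X_i$ and $N_i$. By the data processing inequality,
\[ I(X_1;X_2)\ \ge\ h(Y_1)+h(Y_2)-h(Y_1,Y_2)\ \ge\ -\frac m2\log\Big(1-\frac1{4\sigma^4}\Big)-\xi . \]
As $t\ge m$, we have $\sigma^{-4}\ge1-2/m$, and so $1-\frac1{4\sigma^4}\le\frac34\big(1+\frac2{3m}\big)$. Therefore
\[ I(X_1;X_2)\ \ge\ (r-3)\log(1/\rho)-\frac13-\xi . \]
Since $3\log(1/\rho)<1/2$, the proposition follows once $C_0$ is large enough. \qed

\section{Proofs of the main results}\label{sec:proofs}

Comparing the upper and lower bounds on the mutual information gives the following theorem. Theorems~\ref{th:main}, \ref{th:cover} and \ref{th:flats} all follow from it.

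\begin{theorem}\label{th:system}
There is an absolute constant $C_1$ with the following property. Let $r\ge2$ be an integer, and let $\T$ be a dependency system on at most $n$ vectors with $|\T|\ge r^{C_1}\rho^rn^2$. Then at least $\exp(-r^{C_1})\,n^2$ triples of $\T$ lie in a single subspace of dimension less than $r$.
\end{theorem}

\begin{proof}
By adding unused vectors, we may assume that there are exactly $n$. Since $|\T|\le n^2$, the hypothesis forces $r>1000$ if $C_1$ is large. We may assume that $C_0\ge1$. Set $\eta=r^{-C_0}$ and take $\cS$ from Lemma~\ref{le:additive}. By \eqref{eq:density}, for $C_1$ large,
\[ \Delta(\cS)\ \ge\ c\,r^{C_1-4C_0}\rho^r\ \ge\ r\rho^r . \]
Let $X$ have an extremal distribution on $\cS$. By Item 1 of Lemma~\ref{le:extremal}, its support has at least $\rho^{2r/\eta}n^2\ge\exp(-r^{C_1})n^2$ triples.

Suppose that the vectors in these triples span at least $r$ dimensions. Then the first alternative of Lemma~\ref{le:additive} fails, so $\cS$ is nearly additive. Proposition~\ref{pr:information} and Item 2 of Lemma~\ref{le:extremal} give
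\[ r\log(1/\rho)-2\ \le\ (1+\eta)\big(r\log(1/\rho)-\log r\big)\ \le\ r\log(1/\rho)+1-\log r . \]
This is impossible for $r>1000$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Suppose that $t_2(\V)<(1-d^C\rho^d)\binom n2$. Then $s(\V)>\frac12d^C\rho^dn^2$. Put $r=d+1$. For $C$ large, the system given by Lemma~\ref{le:latin} has at least $r^{C_1}\rho^rn^2$ triples. By Theorem~\ref{th:system}, a proper subspace of $\CC^{d+1}$ contains at least $\exp(-r^{C_1})n^2$ of them. So some hyperplane contains at least $\exp(-r^{C_1}/2)\,n$ points of $\V$. For $C$ large this exceeds $\exp(-d^C)n$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{th:cover}}

Let $L=\log(1/\delta)$, so that $L>2$, and let
\[ r=\Big\lceil\frac{L}{\log(1/\rho)}+C'\log L\Big\rceil . \]
If $C'$ is a large enough absolute constant, then $r^{C_1}\rho^r\le\delta$. Start with the system given by Lemma~\ref{le:latin}. While more than $\delta n^2$ triples remain, apply Theorem~\ref{th:system} and delete the triples lying in the subspace that it provides. The process stops after at most $\exp(r^{C_1})$ rounds, and this number is at most $\exp(L^C)$ for $C$ large. Each subspace corresponds to a flat of dimension at most $r-2$. Every special pair whose triple was deleted lies in one of these flats. Since $1/\log(1/\rho)=2/\log(4/3)$, the theorem follows. \qed

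\subsection{Proof of Theorem~\ref{th:flats}}

Let $x_1,x_2,\dots$ be independent uniformly random points of $\V$, and let $F_j$ be the affine span of the first $j$ of them, with $F_0=\emptyset$. Let $\mathcal E_j$ be the event that $x_1,\dots,x_j$ are affinely independent and $F_j$ contains no other point of $\V$. Call a point $x\in\V\setminus F_j$ {\em $j$-free} if it is the only point of $\V\setminus F_j$ in the span of $F_j$ and $x$. Then $\mathcal E_{j+1}$ holds exactly when $\mathcal E_j$ holds and $x_{j+1}$ is $j$-free. Put $q_j=\Pr[\mathcal E_j\setminus\mathcal E_{j+1}]$, and note that $q_0=0$.

Fix $0\le j\le k-1$ and condition on points $x_1,\dots,x_j$ for which $\mathcal E_j$ holds. Projection from $F_j$ maps $\V\setminus F_j$ onto a set $\V'$ of at most $n$ points, represented by vectors in a space of dimension $r_j=d+1-j$. We claim that
\begin{equation}\label{eq:projected}
s(\V')<r_j^{C_1}\rho^{r_j}n^2 .
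\end{equation}
Otherwise, Lemma~\ref{le:latin} and Theorem~\ref{th:system} give a proper subspace containing at least $\exp(-r_j^{C_1}/2)n$ points of $\V'$. Its preimage gives a hyperplane containing at least as many points of $\V$, which is impossible for $C$ large.

Suppose that $x_{j+1}$ and $x_{j+2}$ are distinct and $j$-free, and that $x_{j+2}$ is not $(j+1)$-free. Since $x_{j+1}$ is $j$-free, we have $x_{j+2}\notin F_{j+1}$. So $F_{j+2}\setminus F_{j+1}$ contains a point $z\in\V$ other than $x_{j+2}$. Since $x_{j+2}$ is $j$-free, the images of $x_{j+1}$, $x_{j+2}$ and $z$ in $\V'$ are three distinct collinear points. The projection is injective on $j$-free points, so there are at most $s(\V')$ such pairs $(x_{j+1},x_{j+2})$.

If $\mathcal E_{j+1}\setminus\mathcal E_{j+2}$ occurs, then $\mathcal E_j$ holds and one of three things happens: $x_{j+2}$ is not $j$-free, or $x_{j+2}=x_{j+1}$, or the pair is of the kind just counted. The first possibility has probability at most $q_j$, because $x_{j+1}$ and $x_{j+2}$ have the same distribution given the earlier points. By \eqref{eq:projected},
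\[ q_{j+1}\le q_j+\frac1n+r_j^{C_1}\rho^{r_j}. \]
Summing this recursion and substituting $l=k-j$, we obtain
\[ 1-\Pr[\mathcal E_{k+1}]=\sum_{j=0}^kq_j\ \le\ \frac{d^2}n+\sum_{l=1}^k l\,(d-k+1+l)^{C_1}\rho^{\,d-k+1+l}. \]
The last sum is $O((d-k)^{C_1}\rho^{d-k})$. The hypothesis implies $n\ge\exp(d^C)$, so $d^2/n\le\rho^d$. Since $d-k\ge2$, the total is at most $(d-k)^C\rho^{d-k}$ for $C$ large. \qed

\subsection{Proof of Proposition~\ref{pr:lattice}}

Let $r=d+1$. Let $\V$ be the set of projective points represented by primitive vectors of $\ZZ^r$ of length at most $N$. A rational projective transformation moves $\V$ into $\mathbb Q^d$. By M\"obius inversion, $n=\Theta_d(N^r)$ and the directions of these vectors become uniformly distributed on the sphere as $N\to\infty$. A proper subspace of $\CC^r$ contains at most $(2N+1)^{r-1}=o(n)$ of them.

Suppose that two of these vectors, $x$ and $y$, are not parallel and form an angle of at least $2\pi/3$. Then
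\[ |x+y|^2\le|x|^2+|y|^2-|x||y|\le\max(|x|^2,|y|^2)\le N^2 . \]
So $x+y$ represents a third point of $\V$ on their line. The proportion of pairs forming such an angle tends to the probability that a fixed coordinate of a random unit vector in $\RR^r$ is at least $1/2$. This coordinate has density $c_r(1-u^2)^{(r-3)/2}$ on $[-1,1]$, where $c_r=\Theta(\sqrt r)$. Integrating over $[\frac12,\frac12+\frac1r]$ gives the lower bound $\Omega(r^{-1/2}\rho^r)$. \qed

\begin{thebibliography}{BDWY13}

\bibitem[BDWY13]{bdwy} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff. Fractional Sylvester--Gallai theorems. {\em Proc. Natl. Acad. Sci. USA} 110, 2013.

\bibitem[Bar98]{barthe} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. {\em Invent. Math.} 134, 1998.

\bibitem[BDSW16]{bdsw} A.~Basit, Z.~Dvir, S.~Saraf and C.~Wolf. On the number of ordinary lines determined by sets in complex space. arXiv:1611.08740, 2016.

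\bibitem[Bec75]{beckner} W.~Beckner. Inequalities in Fourier analysis. {\em Ann. of Math.} 102, 1975.

\bibitem[BL76]{bl} H.~J.~Brascamp and E.~H.~Lieb. Best constants in Young's inequality, its converse, and its generalization to more than three functions. {\em Adv. Math.} 20, 1976.

\bibitem[CC09]{cce} E.~Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. {\em Geom. Funct. Anal.} 19, 2009.

\bibitem[dBP26]{dbp} M.~de Borbon and D.~Panov. The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections. arXiv:2601.15430, 2026.

\bibitem[dZ18]{dz} F.~de Zeeuw. Ordinary lines in space. arXiv preprint, 2018.

\bibitem[DG15]{dg} Z.~Dvir and S.~Gopi. On the number of rich lines in truly high dimensional sets. In {\em Proc. SoCG}, 2015.

\bibitem[DSW14a]{dsw} Z.~Dvir, S.~Saraf and A.~Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. {\em Forum Math. Sigma} 2, 2014.

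\bibitem[DSW14b]{dswlcc} Z.~Dvir, S.~Saraf and A.~Wigderson. Breaking the quadratic barrier for 3-LCC's over the reals. In {\em Proc. STOC}, 2014.

\bibitem[EAM22]{am} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. {\em IEEE Trans. Inform. Theory} 68, 2022.

\bibitem[Eld13]{eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. {\em Geom. Funct. Anal.} 23, 2013.

\bibitem[EM20]{em} R.~Eldan and D.~Mikulincer. Stability of the Shannon--Stam inequality via the F\"ollmer process. {\em Probab. Theory Related Fields} 177, 2020.

\bibitem[GK22]{gk} J.~Geelen and M.~E.~Kroeker. A Sylvester--Gallai-type theorem for complex-representable matroids. arXiv:2212.03307, 2022.

\bibitem[GGMT25]{ggmt} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. {\em Ann. of Math.} 201, 2025.

\bibitem[GT06]{gt06} B.~Green and T.~Tao. Compressions, convex geometry and the Freiman--Bilu theorem. {\em Q. J. Math.} 57, 2006.

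\bibitem[GT13]{gt13} B.~Green and T.~Tao. On sets defining few ordinary lines. {\em Discrete Comput. Geom.} 50, 2013.

\bibitem[GSV05]{gsv} D.~Guo, S.~Shamai and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. {\em IEEE Trans. Inform. Theory} 51, 2005.

\bibitem[Hil73]{hilton} A.~J.~W.~Hilton. On double diagonal and cross Latin squares. {\em J. London Math. Soc.} (2) 6, 1973.

\bibitem[Kel86]{kelly} L.~M.~Kelly. A resolution of the Sylvester--Gallai problem of J.-P.~Serre. {\em Discrete Comput. Geom.} 1, 1986.

\bibitem[KL26]{kl} M.~E.~Kroeker and B.~Lund. Ordinary lines, point degrees, and matroid density. arXiv:2610.21415, 2026.

\bibitem[Lie90]{lieb} E.~H.~Lieb. Gaussian kernels have only Gaussian maximizers. {\em Invent. Math.} 102, 1990.

\bibitem[Zah16]{zahl} J.~Zahl. A note on rich lines in truly high dimensional sets. {\em Forum Math. Sigma} 4, 2016.

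\end{thebibliography}

\end{document}
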